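\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\qexp}{\operatorname{qexp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ot}{\otimes}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{On Hopf Algebras of Dimension $pqr$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Main theorem}

Andruskiewitsch asked whether every complex Hopf algebra of
square-free dimension is semisimple (\cite{a}, Question 6.5). In prime
dimension this is a theorem of Zhu \cite{z}. For two primes $p<q$, Ng
treated $p=2$ \cite{n3}, Etingof and Gelaki treated $q\le 2p+1$
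\cite{eg3}, and Ng reached $q\le 4p+11$ \cite{n4}. Very recently Zhen,
Liu and Yu settled all dimensions $pq$ \cite{zly}. The answer is also
positive for quasitriangular Hopf algebras, by work of Natale and of
Bao, Yu and Zheng (see \cite{byz}). Among products of three distinct
primes, the only dimension we know to have been settled is $30$
\cite{f}.

Here we settle all products of three distinct primes.

\begin{theorem}\label{main}
Let $p,q,r$ be distinct primes. Then every complex Hopf algebra of
dimension $pqr$ is semisimple.
\end{theorem}

The semisimple Hopf algebras of these dimensions are described in
\cite{eno}, Section 9. So the classification is now complete in
dimensions $42$, $66$, $70$, $78$, $102$, $105$, and so on.

On the way we prove a Cauchy theorem in arbitrary dimension. Recall
from \cite{eg2} that the quasi-exponent $\qexp(H)$ is the least $m>0$
such that $u^m$ is unipotent, where $u$ is the Drinfeld element of the
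double $D(H)$.

\begin{theorem}\label{cauchy}
Let $H$ be a finite dimensional complex Hopf algebra with antipode $S$.
Then $\dim(H)$ and $\qexp(H)$ have the same prime divisors. If
$\dim(H)$ is odd, then $S^2$ has odd order.
\end{theorem}

For semisimple $H$, the first statement is due to Etingof and Gelaki
\cite{eg1} and Kashina, Sommerh\"auser and Zhu \cite{ksz}.

We do not answer Andruskiewitsch's question for four or more primes.
For any number of primes, however, we obtain the following.

\begin{corollary}\label{chev}
A complex Hopf algebra of square-free dimension whose coradical is a
Hopf subalgebra is semisimple.
\end{corollary}

\section{Proof of the main theorem}

Let $H$ be a complex Hopf algebra of dimension $n$, with distinguished
grouplike elements $g\in G(H)$, $\alpha\in G(H^*)$. Write $L_h,R_h$ for
left and right multiplication by $h$, and
$f\rightharpoonup h=h_{(1)}f(h_{(2)})$,
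$h\leftharpoonup f=f(h_{(1)})h_{(2)}$. Elements $y\in G(H)$,
$\beta\in G(H^*)$ define commuting Hopf automorphisms
$\Ad(y)h=yhy^{-1}$ and
$\Ad^*(\beta)h=\beta\rightharpoonup h\leftharpoonup\beta^{-1}$.
We use the following standard facts.

\begin{itemize}
\item $H$ is free of rank one over $H^*$ under $\rightharpoonup$ and
under $\leftharpoonup$. The modules $V\ot H$ and $H\ot V$ are free.
Since $H$ is Frobenius, $L_h$ and $R_h$ have the same characteristic
polynomial.
\item A one-sided coideal of $H$ which is stable under left (or right)
multiplication by a subgroup of $G(H)$ is free over that subgroup
\cite{nz}.
\item $S^4=\Ad(g)\Ad^*(\alpha)$ \cite{r1}.
\item If $H$ is semisimple then $S^2=1$. Otherwise $\Tr(S^2)=0$, and
$H^*$ is not semisimple either \cite{lr1}, \cite{lr2}.
\item Let $\Lambda\in H$ be a left integral and $\lambda\in H^*$ a right
integral with $\lambda(\Lambda)=1$. Then $f\lambda=f(g)\lambda$, the
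form $\lambda(ab)$ is nondegenerate, and
$\lambda(ab)=\lambda(S^2(b\leftharpoonup\alpha)a)$. Moreover,
$\Tr(\Phi)=\lambda(S(\Lambda_{(2)})\Phi(\Lambda_{(1)}))$ for every
linear map $\Phi:H\to H$ \cite{r2}.
\end{itemize}

Divisibility is understood in the ring of algebraic integers. If $x$
has finite order and $\ell$ is a prime, $x_\ell$ denotes the
$\ell$-part of $x$. For an operator $\gamma=\gamma'\gamma_\ell$ of
finite order,
\begin{equation}\label{cong}
\Tr(\gamma)=0\quad\Longrightarrow\quad \ell\mid\Tr(\gamma').
\end{equation}
Indeed, the two traces agree modulo every prime above $\ell$, and
$\Tr(\gamma')$ lies in a field unramified at $\ell$.

Our main tool is the following remark on roots of matrices.

\begin{lemma}\label{root}
Let $F\subset\CC$ be a finitely generated field, and $z$ a root of
unity of order divisible by a prime $\ell$. For each power $k$ of
$\ell$, let $E_k$ be a square matrix over $F$, of any size. Then the
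multiplicity of $z$ as an eigenvalue of $E_k^k$ tends to $0$
$\ell$-adically as $k\to\infty$.
\end{lemma}

\begin{proof}
We may assume $z\in F$. The multiplicity is then a sum of degrees
$[F(w):F]$ with $w^k=z$. Such $w$ has order divisible by $\ell k$, so
$k$ divides $[\QQ(w):\QQ]$. The algebraic numbers in $F$ form a number
field $F_0$, and $[F(w):F]=[F_0(w):F_0]$. Hence $k$ divides
$[F(w):F][F_0:\QQ]$.
\end{proof}

In each application, the $E_k$ are built from finitely many fixed
matrices, so they are defined over one finitely generated field.

Let $h_i,h_i^*$ be dual bases of $H,H^*$, and
$W=\sum h_i^*\ot h_i\in H^*\ot H$. Eigenvalues of $W$ are taken in the
regular representation. They do not change if $H$ is replaced by $H^*$.
For an $H$-module $V$, let $m_z(V)$ be the multiplicity of $z$ as an
eigenvalue of $W$ on $H^*\ot V$. It is additive on exact sequences, so
it defines a linear function $m_z$ on the span of the characters in
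$H^*$.

\begin{lemma}\label{W}
Let $z$ be a root of unity of order divisible by a prime $\ell$. Let
$\rho$ be an automorphism of finite order of an $H$-module $V$, and
$\chi(h)=\Tr_V(h\rho)$. Then $m_z(\chi^k)\to0$ $\ell$-adically as $k$
runs over the powers of $\ell$. In particular, if $z$ is an eigenvalue
of $W$ then $\ell\mid n$.
\end{lemma}

\begin{proof}
On $H^*\ot V^{\ot k}$ the element $W$ acts as
$W_{01}W_{02}\cdots W_{0k}=(W_{01}\pi)^k$, where $\pi$ permutes the
copies of $V$ cyclically. The operator $W_{01}\pi$ preserves each
eigenspace of $1\ot\rho^{\ot k}$, and we apply Lemma \ref{root} to
these eigenspaces. For the last claim, note that
$m_z(H^{\ot k})=n^{k-1}m_z(H)$.
\end{proof}

\begin{proposition}\label{adj}
Let $p\ne q$ be primes with $p^2\nmid n$, and let $y\in G(H)$ have
order $p$. If $W$ has an eigenvalue $z$ of finite order divisible by
$pq$, then $q$ divides $\Tr(\Ad(y))$.
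\end{proposition}

\begin{proof}
Put $\chi_j(h)=\Tr(L_hR_y^{-j})$ and $b_j=m_z(\chi_j)$ for $0\le j<p$.
Then $b_0\ne0$, and $b_1,\dots,b_{p-1}$ are Galois conjugate elements
of $\ZZ[e^{2\pi i/p}]$. For a module $V$, the isomorphism
$v\ot h\mapsto h_{(1)}v\ot h_{(2)}$ from the free module to $V\ot H$
carries $y^j\ot R_y^{-j}$ to $1\ot R_y^{-j}$. Hence
$\chi\chi_j=\chi(y^j)\chi_j$ for any linear combination $\chi$ of
characters.

Take $\chi=\frac1p\sum\chi_j$, the character of the fixed space of
$R_y$. If $b_1=0$, then $p\,m_z(\chi^k)=(n/p)^{k-1}b_0$, contrary to
Lemma \ref{W} for $\ell=p$. So $b_1\ne0$. Now
$m_z(\chi_1^k)=\Tr(\Ad(y))^{k-1}b_1$. By Lemma \ref{W} for $\ell=q$,
the number $\Tr(\Ad(y))$ lies in every prime of $\ZZ[e^{2\pi i/p}]$
above $q$. As $q$ is unramified, the result follows.
\end{proof}

Write $X_H=\CC\ot_HX$ for the coinvariants of a module $X$. The space
$(X\ot Y)_H$ is the quotient of $X\ot Y$ by the relations
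$hx\ot y=x\ot S(h)y$. Hence for any module $V$ over
$H\rtimes\langle S^2\rangle$, the formula
\begin{equation}\label{rot}
E[v_1\ot\cdots\ot v_k]=[v_2\ot\cdots\ot v_k\ot S^2v_1]
\end{equation}
defines an operator on $(V^{\ot k})_H$, and $E^k$ is the diagonal
action of $S^2$. For $V=H$ we identify $(H^{\ot k})_H$ with
$H^{\ot(k-1)}$ by $[1\ot x]\mapsto x$. Then
\begin{equation}\label{rotH}
E(h\ot x)=S(h)\cdot(x\ot1),\qquad h\in H,\ x\in H^{\ot(k-2)}.
\end{equation}

From now on, $\tau$ denotes the $2$-part of $S^2$.

\begin{proposition}\label{odd}
If $n$ is odd then $\tau=1$.
\end{proposition}

\begin{proof}
The order of $S^4$ divides $n$, so $\tau^2=1$, and $T=\Tr(\tau)$ is an
odd integer. Let $k$ run over the powers of $2$. The number of
eigenvalues of even order of $E^k$ on $H^{\ot(k-1)}$ is
$(n^{k-1}-T^{k-1})/2$. Its $2$-adic limit is $(n^{-1}-T^{-1})/2$, which
is $0$ by Lemma \ref{root}. Thus $T=n$ and $\tau=1$.
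\end{proof}

Let $D=H^{*\mathrm{cop}}\ot H$ be the Drinfeld double, with $R$-matrix
$\mathcal R=\sum h_i\ot h_i^*$ and Drinfeld element
$u=\sum h_i^*S^{-1}(h_i)$. Recall that $D$ is unimodular, that $S^2$ is
conjugation by $u$, and that
$\Delta(u)=(\mathcal R_{21}\mathcal R)^{-1}(u\ot u)$. The semisimple
part $u_s$ of $u$ has finite order $\qexp(H)$, and the order of $S^2$
divides $\qexp(H)$ (\cite{eg2}, Section 2). The formula
$\lambda_D(fh)=f(S^2\Lambda)\lambda(h)$ defines a right integral in
$D^*$.

\begin{proposition}\label{gauss}
Let $q$ be a prime which divides $n$ but not the order of $S^2$. Let
$u'$ be the part of $u_s$ of order prime to $q$. Then
$\lambda_D(u')\ne\lambda_D(u_s)$. In particular, $q\mid\qexp(H)$.
\end{proposition}

\begin{proof}
By induction, $u^k=\sum h_i^*\Phi_k(h_i)$, where
$$
\Phi_k(h)=S^{-1}(h_{(k)})S^{-3}(h_{(k-1)})\cdots S^{1-2k}(h_{(1)}).
$$
So for $k\ge2$ the trace formula gives
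$$
c_k:=\lambda_D(u^k)=\lambda(S(\Lambda_{(2)})\Phi_{k-1}(\Lambda_{(1)}))
=\Tr(\Phi_{k-1}).
$$
Consider $S^{-2}E$ on $H^{\ot(k-1)}$, with $S^{-2}$ acting diagonally.
By \eqref{rotH}, its partial trace over all factors but the first is
$\Phi_{k-1}$. Thus $c_k=\Tr(S^{-2}E)$. Since $(S^{-2}E)^k=S^{2-2k}$,
the $c_k$ are algebraic integers. Moreover, if $k$ is a power of a
prime $\ell$ and $S^{2k}=S^2$, then
\begin{equation}\label{ck}
c_k\equiv n^{k-1}\quad\text{modulo every prime above }\ell.
\end{equation}

Let $M=\qexp(H)$. By the Jordan decomposition of $u$, for each $j$
there is a polynomial $C_j$ with $C_j(0)=\lambda_D(u_s^j)$ and
$C_j(k)=c_k$ for all $k\equiv j\pmod M$. Its coefficients are
algebraic, since the $c_k$ are. For a large prime
$\ell\equiv1\pmod M$, \eqref{ck} gives $C_1(0)\equiv c_\ell\equiv1$
modulo the primes above $\ell$. There are infinitely many such $\ell$,
so $\lambda_D(u_s)=1$.

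Now choose $j$ congruent to $0$ modulo the $q$-part of $M$ and to $1$
modulo the rest of $M$. Then $u_s^j=u'$. Arbitrarily large powers $k$
of $q$ satisfy $k\equiv j\pmod M$, and \eqref{ck} applies to them.
Hence $\lambda_D(u')=C_j(0)\equiv0$ modulo the primes above $q$. So
$\lambda_D(u')\ne1$.
\end{proof}

Call $H$ \emph{balanced} if $S^2=\Ad(y)\Ad^*(\beta)$ for some
$y\in G(H)$, $\beta\in G(H^*)$ (cf. \cite{kr}). This property is
self-dual.

\begin{lemma}\label{bal}
Let $H$ be balanced, and put $K=\beta y\in G(D)$. Then $S^2=\Ad(K)$ on
$D$, and $v=K^{-1}u$ is central. The eigenvalues of $v$ on $D$ are
those of $\beta(y)W$, with the same multiplicities.
\end{lemma}

\begin{proof}
The automorphisms $S^2$ and $\Ad(K)$ agree on $H$ and preserve
$\mathcal R$, so they agree on $D$. Hence $v$ is central, and
$v\cdot fh=f\beta^{-1}uy^{-1}h$. Under the bijection
$fh\mapsto f\ot S(h)$, this operator becomes right multiplication by
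$(\beta^{-1}\ot y)W$. The latter element is the image of $\beta(y)W$
under the algebra automorphism
$f\ot h\mapsto f(y\,\cdot)\ot(h\leftharpoonup\beta^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
The second statement is Proposition \ref{odd}. A prime divisor of $n$
divides $\qexp(H)$, either because it divides the order of $S^2$, or by
Proposition \ref{gauss}.

Conversely, let $\tilde H=H\rtimes\langle S^2\rangle$. By the $S^4$
formula and Proposition \ref{odd}, $\dim(\tilde H)$ has the same prime
divisors as $n$. Also, $\qexp(H)$ divides $\qexp(\tilde H)$
(\cite{eg2}, Proposition 2.5). But $\tilde H$ is balanced, so its
Drinfeld element is $Kv$. By Lemmas \ref{bal} and \ref{W}, every prime
divisor of $\qexp(\tilde H)$ divides $\dim(\tilde H)$.
\end{proof}

Define $e\in H$ by $\Tr(L_f)=nf(e)$ for $f\in H^*$. Since $ne$ is the
regular character of $H^*$, the element $e$ is a nonzero cocommutative
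idempotent, fixed by all Hopf automorphisms.

For the rest of the paper, $H$ is {\bf non-semisimple} and $n$ is
{\bf square-free}.

\begin{proposition}\label{iso}
Let $H$ be balanced, and let $q$ be a prime divisor of $n$ which does
not divide $|G(H)||G(H^*)|$. Then $W$ has an eigenvalue whose order is
divisible by $q$ and by another prime.
\end{proposition}

\begin{proof}
Assume not. We use the notation of Lemma \ref{bal}. The eigenvalues of
$v$ and $W$ are roots of unity, while $K$, $S^2$ and $\beta(y)$ have
order prime to $q$. Write $1=\sum_\zeta\epsilon_\zeta$, where
$\epsilon_\zeta\in D$ is the central idempotent on which the
eigenvalues of $v$ have $q$-part $\zeta$. Put
$D_\zeta=D\epsilon_\zeta$. By our assumption, for $\zeta\ne1$ the only
eigenvalue of $v$ on $D_\zeta$ is $\beta(y)\zeta$, and
$\dim(D_\zeta)=m_\zeta(H)$. Thus
$u_s-u'=\beta(y)\sum(\zeta-1)K\epsilon_\zeta$, and Proposition
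\ref{gauss} shows that
\begin{equation}\label{nonzero}
\lambda_D(K\epsilon_\zeta)\ne0\quad\text{for some }\zeta\ne1.
\end{equation}
We contradict this in two steps.

1. \emph{Some $D_\zeta$ has dimension prime to $q$.} Put
$$
a_k=\frac1n\Tr(W^k)=\Tr(L_{e_{(1)}\cdots e_{(k)}}),\qquad
s=\frac1n\sum_{\zeta\ne1}(1-\zeta)\dim(D_\zeta).
$$
Since $e$ is cocommutative, the cyclic permutation $\pi$ preserves
$eH^{\ot k}$, and $a_k$ is its trace there. So
$a_k\in\ZZ[e^{2\pi i/k}]$. If a prime $\ell$ divides $k$ and $n$, then
$$
a_k^\ell\equiv\Tr(\pi^\ell|eH^{\ot k})=n^{\ell-1}a_{k/\ell}\equiv0
\pmod\ell.
$$
Let $q^cN$, with $q\nmid N$, be a common multiple of $n$ and of the
orders of the eigenvalues of $W$. If $k\equiv1\pmod{q^c}$ and
$N\mid k$, then $s=n-a_k$. So $s$ is an algebraic integer lying in two
cyclotomic fields of coprime conductors. Hence $s\in\ZZ$, and $n/q$
divides $s$. If instead $q^c\mid k$ and $k\equiv1\pmod N$, then
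$s=a_k-a_1$. As $|a_k|\le n$ and $a_1=\dim(eH)>0$, we get $s<n$. Also
$s>0$, by \eqref{nonzero}. Therefore $q\nmid s$. But if $q$ divided all
$\dim(D_\zeta)$, then $(n/q)s$ would lie in a prime above $q$. This
proves the claim.

2. Let $Q$ be a projective $D$-module of dimension prime to $q$. By
\cite{bbg}, Theorem 1, the rule $d(D\epsilon)=\lambda_D(K\epsilon)$,
for idempotents $\epsilon$, defines an additive function on projective
$D$-modules, and $d(P\ot X)=d(P)\Tr_X(K)$ for all modules $X$. We have
$\Tr_Q(K)=0$. Otherwise $\CC$ would be a summand of the projective
module $Q\ot Q^*$, so $D$, and hence $H$, would be semisimple.

Let $k$ run over the powers of $q$, and put
$X_{\zeta'\zeta}=\epsilon_{\zeta'}(D_\zeta\ot Q^{\ot k})$. Then
\begin{equation}\label{rows}
\sum_{\zeta'}d(X_{\zeta'\zeta})=0,\qquad
\sum_{\zeta'}d(X_{\zeta\zeta'})=\dim(Q)^k\,d(D_\zeta).
\end{equation}
We claim that for $\zeta'\ne\zeta$, the multiplicity in
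$X_{\zeta'\zeta}$ of each indecomposable projective module tends to $0$
$q$-adically.

Indeed, let $P=D_\zeta$, $\theta=v^{-1}$, and let $c$ be the braiding,
so that $\theta_{X\ot Y}=c_{Y,X}c_{X,Y}(\theta_X\ot\theta_Y)$. Omitting
identity factors, put
$$
B_{X,Y}=c_{X,Y}\,\theta_{P\ot X}\,\theta_P^{-1}:
P\ot X\ot Y\to P\ot Y\ot X.
$$
The hexagon axioms give
$c_{Y,X}\theta_{P\ot Y}\theta_P^{-1}c_{X,Y}
=\theta_{P\ot X\ot Y}\theta_{P\ot X}^{-1}$, and hence
$B_{Y,Z\ot X}B_{X,Y\ot Z}=B_{X\ot Y,Z}$. So $B=B_{Q,Q^{\ot(k-1)}}$
satisfies $B^k=\theta_{P\ot Q^{\ot k}}\theta_P^{-1}$. Let $U$ be a
simple module with $\epsilon_{\zeta'}U=U$. The eigenvalues of $B^k$ on
$\Hom_D(P\ot Q^{\ot k},U)$ lie in a fixed finite set of roots of unity,
all with $q$-part $\zeta/\zeta'\ne1$. By Lemma \ref{root}, the
dimension of this space tends to $0$, as claimed.

The values of $d$ generate a free abelian group of finite rank.
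Subtracting the equations \eqref{rows}, we see that
$\dim(Q)^kd(D_\zeta)$ tends to $0$ $q$-adically in this group. Hence
$d(D_\zeta)=0$ for all $\zeta$, contrary to \eqref{nonzero}.
\end{proof}

\begin{lemma}\label{parity}
(i) If $y\in G(H)$ and $\beta\in G(H^*)$ have the same prime order
$\ell$, then $\beta(y)\ne1$.

(ii) One has $\det(S^2)=1$, $\tau^2=1$ and $\Tr(\tau)\equiv n\pmod 4$.
In particular, $\Tr(\tau)\ne0$.
\end{lemma}

\begin{proof}
(i) The left coideal $N=\{h:\beta\rightharpoonup h=h\}$ has dimension
$n/\ell$. If $\beta(y)=1$ then $yN=N$, so $\ell$ divides $n/\ell$,
which is false.

(ii) The map $b\mapsto S^2(b\leftharpoonup\alpha)$ relates a
nondegenerate form to its transpose, so it has determinant $1$. As $H$
is free over $\langle\alpha\rangle$, it follows that $\det(S^2)$ is $1$
if $\alpha$ has odd order, and $-1$ otherwise. By duality the same
holds for $g$.

Suppose both orders are even, and let $\beta=\alpha_2$. By (i),
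$\beta(g)=-1$. The automorphism $h\mapsto\beta\rightharpoonup h$
preserves the form $\lambda(ab)$, so this form is nondegenerate on $N$.
The involution $h\mapsto h\leftharpoonup\beta$ preserves $N$ and
changes the sign of the form. This is impossible, since $\dim(N)=n/2$
is odd.

So both orders are odd. Hence $\tau^2=1$ and $\det(S^2)=1$. Thus
$\det(\tau)=1$, and the $(-1)$-eigenspace of $\tau$ has even dimension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chev}]
Let $H$ be a counterexample. Passing to the associated graded Hopf
algebra, we may assume that $H$ is graded, with semisimple part $H_0$
in degree zero. Then $\qexp(H)$ is the least common multiple of
$\qexp(H_0)$ and the order of $S^2$ (\cite{eg2}, Proposition 4.3). Also
$g\in H_0$ and $\alpha\in H_0^*$. So by Theorem \ref{cauchy} and the
$S^4$ formula, every odd prime divisor of $n$ divides $\dim(H_0)$. Thus
$n=2\dim(H_0)$. Since $S^2=1$ on $H_0$ and $\Tr(S^2)=0$, the other
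eigenvalues of $S^2$ are all $-1$. So $\Tr(\tau)=0$, contrary to Lemma
\ref{parity}.
\end{proof}

\begin{lemma}\label{tr}
Let $y\in G(H)$ have prime order $\ell$, and let $H^y$ be the fixed
space of $L_y$. Let $\gamma$ be a Hopf automorphism fixing $y$. Then
each of $\Tr(\gamma L_y^i)$, $\Tr(\gamma R_y^i)$ equals $0$ or
$\Tr(\gamma)$. Hence
$$
\ell\,\Tr(\gamma|H^y)=j\,\Tr(\gamma)\quad\text{for some }1\le j\le\ell.
$$
Moreover, $\Tr(\Ad(y))$ is a nonzero multiple of $\ell$.
\end{lemma}

\begin{proof}
The bijection $a\ot b\mapsto a_{(1)}\ot a_{(2)}b$ carries
$\gamma L_y^i\ot\gamma$ to $\gamma L_y^i\ot\gamma L_y^i$. Taking traces
gives the claim for $L_y$. For $R_y$, use
$a\ot b\mapsto a_{(1)}\ot ba_{(2)}$. Summing over $i$ gives the
formula.

Let $\gamma=\Ad(y)$. Since $\dim(H^y)=n/\ell$ is prime to $\ell$,
\eqref{cong} gives $\Tr(\gamma|H^y)\ne0$. Also $j<\ell$, because
$\gamma L_y^{-1}=R_y^{-1}$ has trace $0$.
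\end{proof}

\begin{lemma}\label{square}
Let $\ell$ be an odd prime, and let $\gamma=\gamma'\gamma_\ell$ be a
power of $S^2$ with $\gamma_\ell\ne1$ and $\Tr(\gamma)=0$. Then
$\ell^2\mid\Tr(\gamma')$. Consequently, the order of $S^2$ has at least
two prime divisors.
\end{lemma}

\begin{proof}
The element $\gamma_\ell$ generates the same group as
$\Ad(g_\ell)\Ad^*(\alpha_\ell)$. By duality, we may assume
$y=g_\ell\ne1$. Lemma \ref{tr} gives $\Tr(\gamma|H^y)=0$, so $\ell$
divides $\Tr(\gamma'|H^y)$ by \eqref{cong}. It remains to show that
$\Tr(\gamma'L_y^i)=0$ for $0<i<\ell$, for then
$\Tr(\gamma')=\ell\,\Tr(\gamma'|H^y)$.

If $\alpha_\ell\ne1$, conjugation by the map
$h\mapsto\alpha_\ell\rightharpoonup h$ multiplies $\gamma'L_y^i$ by
$\alpha_\ell(y)^i$, which is not $1$ by Lemma \ref{parity}. If
$\alpha_\ell=1$, then $\gamma'\Ad(y^i)$ generates
$\langle\gamma\rangle$, so it has trace $0$ by Galois conjugation. Then
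$\gamma'L_y^i=\gamma'\Ad(y^i)R_y^i$ has trace $0$ by Lemma \ref{tr}.

For the last claim, $S^2\ne\tau$ by Lemma \ref{parity}. If the order of
$S^2$ were a power of an odd prime $\ell$, we would get $\ell^2\mid n$.
\end{proof}

If $n$ is odd, then $S^2$ is a power of $S^4$ by Proposition \ref{odd},
so $H$ is balanced. Our next goal is the same conclusion in dimension
$2pq$. Up to the end of Proposition \ref{even}, assume that
${\bf n=2pq}$, where $p<q$ are odd primes.

\begin{lemma}\label{T}
One has $\Tr(\tau)=2p^2t$, where $t$ is odd and prime to $q$. Moreover,
$H$ or $H^*$ has a grouplike element of order $p$.
\end{lemma}

\begin{proof}
Write $S^2=\tau\sigma_p\sigma_q$, the product of its primary parts, and
put $T'=\Tr(\tau\sigma_p)$. Suppose $T'\ne0$. Then $\sigma_q\ne1$, so
$q^2\mid T'$ by Lemma \ref{square}. If $\sigma_p=1$, then $T'$ is also
even, which is impossible as $2q^2>n$. So $\sigma_p\ne1$, and Lemma
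\ref{tr} applies to $H$ or $H^*$ with $\ell=p$ and
$\gamma=\tau\sigma_p$. If $j<p$, then $T'$ is divisible by $pq^2>n$. If
$j=p$, then all conjugates of $T'$ have absolute value at most
$2q<q^2$. Both are impossible.

Hence $T'=0$. By Lemma \ref{parity}, $\sigma_p\ne1$, which gives the
grouplike element. By Lemmas \ref{square} and \ref{parity},
$\Tr(\tau)=2p^2t$ with $t$ odd. Finally, $|\Tr(\tau)|\le n$ gives
$|t|<q$.
\end{proof}

Replacing $H$ by $H^*$ if necessary, we assume that $G(H^*)$ has a
subgroup $G$ of order $p$.

\begin{lemma}\label{der}
There is a function $\delta$ from $H$-modules to $\ZZ/2\ZZ$, additive
on exact sequences and invariant under Hopf automorphisms, such that
$$
\delta(U\ot V)=\delta(U)\dim(V)+\dim(U)\delta(V),\qquad \delta(H)=1.
$$
\end{lemma}

\begin{proof}
Let $w(V)$ be the determinant of $W$ on $H^*\ot V$. Then
$w(U\ot V)=w(U)^{\dim(V)}w(V)^{\dim(U)}$. Taking $U=H$ gives
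$w(V)^n=1$. Define $\delta$ by $(-1)^{\delta(V)}=w(V)^{n/2}$. Only
$\delta(H)=1$ needs proof.

The operators $W'(a\ot b)=a_{(1)}\ot a_{(2)}b$ and
$W''(a\ot b)=a_{(2)}\ot ba_{(1)}$ on $H\ot H$ are the actions of $W$ on
a free left and a free right module of rank one. So both have
determinant $w(H)$. Put
\begin{gather*}
J_1(a\ot b)=a_{(1)}\ot ba_{(2)},\qquad
J_2(a\ot b)=aS(b_{(1)})\ot b_{(2)},\\
J_3(a\ot b)=a_{(2)}\ot a_{(1)}b.
\end{gather*}
Conjugation by $1\ot S$ takes $J_1$ to $(W')^{-1}$ and $J_3$ to
$(W'')^{-1}$. Conjugation by the flip takes $J_2$ to $(W'')^{-1}$. Now
$J_2J_1(a\ot b)=S(b_{(1)})\ot b_{(2)}a$, so
$J_3J_2J_1(a\ot b)=S(b)\ot a$. By Lemma \ref{parity},
$$
w(H)^{-3}=\det(S)^n(-1)^{n(n-1)/2}=-1.
$$
Since $n/2$ is odd, $\delta(H)=1$.
\end{proof}

Let $\gamma$ be $1$ or $\tau$. Put
$H_\gamma=H\rtimes\langle\gamma\rangle$ and
$T_\gamma=\Tr(\gamma)\ne0$. For an $H_\gamma$-module $V$, define
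$\chi_V\in H^*$ by $\chi_V(h)=\Tr_V(h\gamma)$. These elements span a
subring $A_\gamma\subset H^*$ over $\ZZ$, which contains $G$. A basis
of $A_\gamma$ is formed by the $\chi_U$, where $U$ runs over the
$\gamma$-stable simple $H$-modules, each with a chosen extension to
$H_\gamma$. (For $\gamma=\tau$, the other extension gives $-\chi_U$,
and the remaining simple $H_\tau$-modules give $0$.) Put $\phi(b)=b(1)$
for $b\in A_\gamma$, and $x=\chi_H$. Then $\phi(x)=T_\gamma$ and
$bx=xb=\phi(b)x$.

A projective $H_\gamma$-module $P$ defines an additive map
$$
\xi_P:A_\gamma\to\ZZ,\qquad
\xi_P(\chi_V)=\Tr(\gamma|(P\ot V)_H)=\Tr(\gamma|\Hom_H(P,V^*)).
$$
Let $P_U$ be the projective cover of $U^*$ over $H_\gamma$. Then the
$\xi_{P_U}$ form the basis dual to the $\chi_U$. For a linear function
$\xi$ on $A_\gamma$, put $C(\xi)=\sum_U\xi(\chi_U)\chi_{P_U}$. Then
$C(\xi_P)=\chi_P$ for all projective $P$. In particular $C(\phi)=x$.
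Since $\xi_{P\ot V}=\xi_P(\chi_V\,\cdot)$, we have
\begin{equation}\label{C}
C(\xi)b=C(\xi(b\,\cdot)),\qquad b\in A_\gamma.
\end{equation}

Let $\psi$ be a ring homomorphism from $A_\gamma$ to a field of
characteristic zero, and put
$$
f(\psi)=\psi(C(\psi))=\sum_U\psi(\chi_U)\psi(\chi_{P_U}).
$$
This is an algebraic integer, and $f(\phi)=T_\gamma$. By \eqref{C},
$C(\psi)b=\psi(b)C(\psi)$. Hence $\psi'(C(\psi))=0$ for homomorphisms
$\psi'\ne\psi$. So the elements $e_\psi=C(\psi)/f(\psi)$, defined when
$f(\psi)\ne0$, are nonzero orthogonal idempotents.

Below, $\ZZ_2$ denotes the $2$-adic integers.

\begin{lemma}\label{rel}
There are ring homomorphisms $\psi_\gamma:A_\gamma\to\ZZ_2$, for
$\gamma=1,\tau$, with the following properties. One has
$\psi_\gamma\ne\phi$, the numbers $f_\gamma=f(\psi_\gamma)$ are
nonzero, $e_\phi+e_{\psi_\gamma}\in A_\gamma\ot\ZZ_2$, and
\begin{equation}\label{four}
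\frac1n+\frac1{f_1}=\frac1{T_\tau}+\frac1{f_\tau}\in\ZZ_2.
\end{equation}
\end{lemma}

\begin{proof}
Consider the direct sum of the $U^*$ over all simple $H$-modules $U$
with $\delta(U)=1$. Its summands are permuted by the cyclic group
$\langle S^2\rangle$, so it extends to a module over
$H\rtimes\langle S^2\rangle$. Let $V$ be the projective cover of this
module. It is also the projective cover over $H$, so
$\dim\Hom_H(V,U^*)\equiv\delta(U)$ for all simple $U$.

Fix $\gamma$, and put $A=A_\gamma\ot\ZZ_2$ and $a=\chi_V$. Since
$\delta$ is $\gamma$-invariant, it induces a map $A\to\ZZ/2\ZZ$ with
$\delta(bb')=\delta(b)\phi(b')+\phi(b)\delta(b')$ and $\delta(x)=1$.
Modulo $2$ we have $\xi_V\equiv\delta$. Hence
$\phi(a)=\xi_V(x)\equiv1$, and \eqref{C} gives
$$
ab\equiv\delta(b)x+\phi(b)a\pmod{2A}.
$$
So $a^3\equiv a$, and $a$ generates a right ideal of $A/2A$ with basis
$a,x$. Therefore, as $k$ runs over the powers of $2$, $a^k$ converges
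to an idempotent $\eta$ such that $\eta A$ has rank $2$ and
$\phi(\eta)=1$.

Over $\QQ_2$, the right module $\eta A$ is the direct sum of the
submodules spanned by the idempotents $e_\phi=x/T_\gamma$ and
$\eta-e_\phi$. Let $\psi_\gamma$ be the homomorphism by which $A$ acts
on the second one. It kills $x$, so $\psi_\gamma\ne\phi$.

Passing to a subsequence, we may assume that $a^{k-1}$ converges to
some $a'\in\eta A$. Put $\xi=\xi_V(a'\,\cdot)$. Then
$\xi=c\phi+c'\psi_\gamma$ for some scalars $c,c'$, and
$C(\xi)=aa'=\eta$. Applying $\phi$ and $\psi_\gamma$ to the last
equality gives $cT_\gamma=c'f_\gamma=1$. Hence
$\eta=e_\phi+e_{\psi_\gamma}$, and
$$
\frac1{T_\gamma}+\frac1{f_\gamma}=\xi(1)
=\lim\Tr(\gamma|(V^{\ot k})_H).
$$
Finally, apply Lemma \ref{root} to the operator \eqref{rot}. It shows
that the dimension of the $(-1)$-eigenspace of $\tau$ on
$(V^{\ot k})_H$ tends to $0$. So the limits for $\gamma=1$ and
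$\gamma=\tau$, taken along a common subsequence, agree.
\end{proof}

The values of $\psi_1,\psi_\tau$ are algebraic integers. We embed the
field they generate in $\CC$.

\begin{lemma}\label{max}
Some Galois conjugate of $f_1$ or $f_\tau$ has absolute value at
least $n$.
\end{lemma}

\begin{proof}
Fix $\gamma$, and let $\psi$ be $\phi$ or a Galois conjugate of
$\psi_\gamma$. Put
$$
\rk(\psi)=\dim(H^*e_\psi)=n\,e_\psi(e).
$$
The elements of $A_\gamma$ take integer values at $e$, since
$\chi_V(e)=\Tr(\gamma|eV)$. Therefore conjugate homomorphisms have
equal rank, $\rk(\phi)+\rk(\psi_\gamma)$ is even (by Lemma \ref{rel}),
and
\begin{equation}\label{div}
n\mid\rk(\psi)f(\psi).
\end{equation}
Since $\ZZ_2$ contains no root of unity of order $p$, all these $\psi$
are trivial on $G$. So the left ideals $H^*e_\psi$ are independent
subspaces of $H^*\sum_{\beta\in G}\beta$, and their dimensions add up
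to at most $2q$.

For $\gamma=\tau$ we have $\rk(\phi)=q\Tr(\tau|eH)/(pt)$. This is a
multiple of $q$ strictly between $0$ and $2q$. So it equals $q$, and
$\Tr(\tau|eH)=pt$ is odd. Hence for $\gamma=1$ the number
$\rk(\phi)=\dim(eH)$ is odd too. Thus $\rk(\psi_\gamma)$ is odd for
both $\gamma$, and $2\mid f_\gamma$ by \eqref{div}. If
$q\nmid f_\gamma$, then \eqref{div} gives $\rk(\psi_\gamma)=q$. In that
case there is no room for a second conjugate of $\psi_\gamma$, so
$f_\gamma\in\ZZ$.

Rewrite \eqref{four} as
\begin{equation}\label{dio}
\frac1{f_1}-\frac1{f_\tau}=\frac1{2p^2t}-\frac1{2pq}.
\end{equation}
The right side has $p^2$ in its denominator, so $p^2\mid f_1f_\tau$.
Consider two cases.

1. Both $f_1$ and $f_\tau$ are divisible by $q$. Then $f_1f_\tau$ is a
nonzero multiple of $n^2$, and the lemma follows.

2. One of them is not divisible by $q$. Then it lies in $\ZZ$, and by
\eqref{dio} so does the other. By \eqref{four}, both are twice an odd
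number. By \eqref{dio}, one of them is divisible by $p^2$. If this one
is also divisible by $q$, we are done. If not, \eqref{dio} shows that
the other one is $2qs$ with $s\equiv\pm p\pmod q$. As $s$ and $p$ are
odd, $s\equiv\pm p\pmod{2q}$. Hence $|s|\ge p$, as desired.
\end{proof}

\begin{proposition}\label{even}
$H$ is balanced.
\end{proposition}

\begin{proof}
By Lemma \ref{max}, for some $\gamma$ there is a homomorphism
$\psi:A_\gamma\to\CC$ with $\psi\ne\phi$ and $|f(\psi)|\ge n$. The
Frobenius--Perron theorem, applied to the Grothendieck ring of
$H_\gamma$, gives $|\psi(\chi_V)|\le\dim(V)$ for all $V$. So
$$
n\le|f(\psi)|\le\sum_U\dim(U)\dim(P_U)\le n.
$$
Hence all simple $H$-modules are $\gamma$-stable, and
$|\psi(\chi_V)|=\dim(V)$ whenever $V$ is a simple or an indecomposable
projective $H_\gamma$-module.

For simple $U$, put $z(U)=\psi(\chi_U)/\dim(U)$. By the equality case
of the triangle inequality, $z$ is constant on blocks, and it equals
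$z(U)z(U')$ on every composition factor of $U\ot U'$. So the central
element $z\in H_\gamma$ which acts by $z(U)$ on the block of $U$ is
grouplike.

Suppose $\gamma=1$. Then $z\ne1$, since $\psi\ne\phi$. The dimension of
the Hopf algebra $H/(z-1)H$ has at most two prime factors, so this Hopf
algebra is semisimple by \cite{z}, \cite{n3}, \cite{zly}. It is a
direct factor of the algebra $H$. So the trivial $H$-module is
projective and $H$ is semisimple, a contradiction.

Thus $\gamma=\tau$. Then $z$ acts by $-1$ on the sign representation of
$H_\tau$, so $z=y\tau$ with $y\in G(H)$. Since $z$ is central,
$\tau=\Ad(y^{-1})$. As $S^2$ is the product of $\tau$ and a power of
$S^4$, we are done.
\end{proof}

Finally, let $n$ be {\bf any product of three distinct primes}. We have
shown that $H$ is balanced, say $S^2=\Ad(y)\Ad^*(\beta)$.

\begin{lemma}\label{two}
Exactly two primes divide $|G(H)||G(H^*)|$, and the order of $S^2$ is
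their product.
\end{lemma}

\begin{proof}
By Lemma \ref{square}, it suffices to show that not all three primes
divide $|G(H)||G(H^*)|$. Otherwise, up to duality, $|G(H)|=n/\ell$ for
a prime $\ell$, and $H^*$ has a grouplike element $\omega$ of order
$\ell$. The projective module $H\ot_{\CC[G(H)]}\CC$ has dimension
$\ell$. It maps onto each of the $\ell$ one-dimensional modules
$\omega^i$, because they are trivial on $G(H)$. So it is their direct
sum, and the trivial module is projective, a contradiction.
\end{proof}

Now let $q$ be the prime divisor of $n$ which does not divide
$|G(H)||G(H^*)|$. By Proposition \ref{iso}, $W$ has an eigenvalue of
order divisible by $pq$ for some prime $p\ne q$. By Lemma \ref{W},
$p\mid n$. Write $n=pqr$, so that $S^2$ has order $pr$. By duality, we
may assume that $\Ad(y_p)\ne1$. Put $T=\Tr(\Ad(y_p))$. By Lemma
\ref{tr} and Proposition \ref{adj}, $T$ is a nonzero multiple of $pq$.

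It is also a multiple of $r$. Indeed, suppose $y$ or $\beta$ has order
$pr$. Then $W$ has an eigenvalue of order $pr$, since it acts as $y$ on
$\CC_y\ot H$ and as $\beta$ on $H^*\ot\CC_\beta$. So Proposition
\ref{adj} gives $r\mid T$. Otherwise $y$ has order $p$ and $\beta$ has
order $r$, and $r\mid T$ follows from \eqref{cong} applied to $S^2$.

Thus $T/n$ is a nonzero algebraic integer. But $\Ad(y_p)$ is a
non-scalar operator of finite order on a space of dimension $n$, so all
conjugates of $T/n$ have absolute value less than $1$. This
contradiction proves Theorem \ref{main}.

\section{Acknowledgments}

Several ingredients come from earlier work. Congruences for traces of
cyclic rotations underlie the semisimple Cauchy theorem of \cite{ksz}.
The operator \eqref{rotH} is the cyclic operator of \cite{cm}, and the
numbers $c_k$ are twisted forms of the indicators studied in
\cite{kmn}, \cite{s}. Lemmas \ref{parity}(ii) and \ref{square} adapt
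results of Ng \cite{n1}, \cite{n2}, \cite{n3}; see also \cite{byz}. The
idempotent $e$ goes back to Larson and Radford. Its integrality on
characters, applied to the ideal cut out by a group of order $p$, is
central in \cite{zly}. The three-term identity in Lemma \ref{der} is a
form of the Kac system relation of \cite{bs}, and the numbers $f(\psi)$
are analogs of the formal codegrees of \cite{o}.

\end{document}
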